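\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oF}{\overline F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fP}{\mathfrak P}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{mydef}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{subsection}

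\title{Points of bounded height on quotients by finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Batyrev--Manin conjecture, quotient variety, symmetric power, $G$-torsor}

\begin{document}

\begin{abstract}
Let $F$ be a number field. We prove the asymptotic formula predicted by the Batyrev--Manin conjecture for two families of quotients by finite groups which need not be commutative. The first consists of the symmetric powers $\Sym^n\PP^m_F$ with $m\geq 4(\lceil\log_2 n\rceil+1)^2$, and of those with $n\leq 5$ and $m\geq 3$. For $n\geq 3$ and $m\geq 2$, earlier results required $m$ to be at least linear in $n$. The second consists of quotients $\PP(V)/G$, and includes the quotient attached to the regular representation of every finite group of order greater than~$4$. The leading constants are convergent sums over torsors. The main step is a bound, in terms of the height alone, for the number of fields which are generated by a point in general position.
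\end{abstract}
\maketitle

\section{Introduction}

\subsection{Batyrev--Manin conjecture}
By Northcott's theorem, a projective variety over a number field $F$ has finitely many rational points of bounded height. For projective spaces, their number was estimated by Schanuel \cite{Schanuel}. For Fano varieties, the answer is predicted by a conjecture of Batyrev and Manin \cite{BM}. It was extended to singular varieties in \cite{BT} and \cite{Yasuda}, and the removal of a thin set is discussed in \cite{PeyreThin} and \cite{LST}. We are concerned with the following case.

\begin{conj}\label{conj}
Let $Y$ be a Fano $F$-variety of Picard number one, with $\QQ$-factorial terminal singularities and a Zariski dense set of rational points. Let $\mathcal H$ be an anticanonical height. There exist a thin set $Z\subset Y(F)$ and $C>0$ such that
$$\#\{y\in Y(F)-Z\mid \mathcal H(y)\leq B\}\sim_{B\to\infty}CB.$$
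\end{conj}

\subsubsection{}
Quotients by finite groups are basic examples of singular Fano varieties. The symmetric power $\Sym^n\PP^m=(\PP^m)^n/\mathfrak S_n$ is of particular interest, since its rational points parametrize the points of degree $n$ of $\PP^m$. The counting results closest to ours concern:
\begin{itemize}
\item toric varieties \cite{BTtoric}, among which are the quotients of a projective space by a diagonal group;
\item points of any degree on $\PP^1$ \cite{MV};
\item quadratic points on $\PP^m_\QQ$ \cite{Schmidt}, and the symmetric squares of $\PP^2$ and of $\PP^1\times\PP^1$ \cite{LeRudulier};
\item points of degree $n$ on $\PP^m$ when $m>n$ and $F=\QQ$ \cite{Gao}, and when $m$ exceeds roughly $5n/2$ and $F$ is arbitrary \cite{Widmer}; see \cite{Guignard} for extensions of these results.
\end{itemize}
When $m<n$, the points of degree $n$ which lie on a rational line are already more numerous than Conjecture \ref{conj} allows. In this range, one has to remove a closed subset, and the proof has to make use of its removal.

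\subsection{Quotients and torsors}
Let a finite group $G$ act faithfully on a variety~$X$. The fiber over a general rational point of $X/G$ is a $G$-torsor, and the point lifts to the twist of $X$ by this torsor. The number of points of $X/G$ is thus a sum over torsors. Yasuda \cite{Yasuda} has used this decomposition to relate heuristically the conjectures of Manin and of Malle; see also \cite{DY}.

\subsubsection{}
In the cases that we consider, each term of the sum has a known asymptotic behaviour. The difficulty is to exchange the sum and the limit. A twist of very large discriminant may have many more points of small height than its leading constant suggests, and one has to show that these points are negligible.

\subsection{Principal results}
For $P\in\PP^m(\oF)$, let $H(P)$ be the $[F:\QQ]$-th power of the absolute multiplicative Weil height of $P$.

\subsubsection{}
Let $n\geq 2$, let $m\geq 3$ and let $Y=\Sym^n\PP^m_F$. By the Reid--Tai criterion, the variety $Y$ is as in Conjecture \ref{conj}. For $y=P_1+\dots+P_n\in Y(F)$, we set $H(y)=\prod_jH(P_j)$. The function $H^{m+1}$ is an anticanonical height. We call $y$ \emph{irreducible} if the points $P_j$ are distinct and conjugate over $F$. The remaining points form a thin set, as they lift to $\Sym^a\PP^m\times\Sym^{n-a}\PP^m$ for some $0<a<n$.

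For a number field $K$, Schanuel's constant is
$$c_m(K):=\frac{h_KR_K}{w_K\zeta_K(m+1)}\bigg(\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{\Delta_K}}\bigg)^{m+1}(m+1)^{r_1+r_2-1},$$
with the usual notation for the class number, the regulator, the number of roots of unity and the signature.

\begin{thm}\label{thmsym}
Suppose that one of the following conditions holds:
\begin{enumerate}
\item $m\geq 4(\lceil\log_2n\rceil+1)^2$;
\item $n\leq 5$ and $m\geq 3$.
\end{enumerate}
There exists a dense open $U\subset\Sym^n\PP^m_F$ such that
$$\#\{y\in U(F)\mid y\text{ is irreducible},\ H(y)\leq B\}\sim_{B\to\infty}\bigg(\sum_{K}\frac{c_m(K)}{\#\Aut(K/F)}\bigg)B^{m+1},$$
where the sum runs over the isomorphism classes of extensions $K/F$ of degree $n$ and converges. In particular, Conjecture \ref{conj} holds for $\Sym^n\PP^m_F$ and the height~$H^{m+1}$.
\end{thm}

We do not prove the conjecture for all pairs $(n,m)$. By Proposition \ref{converse}, the conclusion of the theorem implies that $F$ has $O(X^{m/2+\epsilon})$ extensions of degree $n$ and discriminant at most $X$. Thus one cannot replace Condition (1) by a bound of smaller order than $(\log n)^2$ without also improving the exponent $O((\log n)^2)$ of Lemke Oliver and Thorne \cite{LOT}.

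\subsubsection{}\label{parlin}
Let $G$ be a non-trivial finite group and let $V=F^\nu$ be a representation of $G$. For $x\in\PP(V)(\oF)$, let $H(x)$ be the height of the point $(hx)_{h\in G}$ of $\PP^{\nu\#G-1}$. This function is $G$-invariant, so it descends to $\PP(V)/G$.

\begin{thm}\label{thmlin}
Suppose that one of the following conditions holds:
\begin{enumerate}
\item $\#G>4$ and $V$ contains the regular representation $F[G]$;
\item for every $h\in G-\{1\}$, every eigenspace of $h$ in $V\otimes\oF$ has codimension at least $4(\#G)^4$.
\end{enumerate}
There exist a dense open $U\subset\PP(V)/G$ and $C>0$ such that
$$\#\{y\in U(F)\mid H(y)\leq B\}\sim_{B\to\infty}CB^{\nu}.$$
\end{thm}

Under either condition, the quotient is terminal by the Reid--Tai criterion and $H^\nu$ is an anticanonical height, so this is again a case of Conjecture \ref{conj}. The constant $C$ is given in (\ref{constant}). By Saltman's theorem \cite{Saltman}, some of these varieties are not stably rational even over $\CC$.

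\subsection{Overview}
\subsubsection{}
In Section \ref{seclattices}, we bound the number of points of $\PP^m(K)$ uniformly in~$K$. The use of successive minima of ideal lattices for this purpose goes back to Gao \cite{Gao} and Widmer \cite{Widmer}. We control the largest minimum by duality. For the ring of integers, the resulting bound appears in \cite{BSTTTZ}.

\subsubsection{}
In Section \ref{secsym}, we prove Theorem \ref{thmsym}. To a point of degree $n$ we attach a vector of traces, weighted by a short element of a dual lattice. Its size does not grow with the discriminant, it lies on a secant variety of small dimension, and it determines the field of the point. Encoding a field by traces of monomials is the idea of Ellenberg and Venkatesh \cite{EV}, refined in \cite{LOT} following work of Couveignes \cite{Couveignes}. These authors count fields by discriminant and choose the point in the field. Here the point is given, and the weight is what allows us to count by its height. The field is recovered by the classical catalecticant method \cite{IK}.

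\subsubsection{}
In Section \ref{seclin}, we prove Theorem \ref{thmlin}. We estimate the minima of the lattices in a twist of $V$ in terms of the ramification of the torsor.

\subsection{Conventions}
We set $d=[F:\QQ]$ and $\Gamma_F=\Gal(\oF/F)$, and we fix an embedding $\oF\subset\CC$. For a number field $K$, we write $\Delta_K$ for the absolute value of its discriminant, $\fd_K$ for its different over $\QQ$, and $\Nm$ for the absolute norm of ideals.

We always assume $B\geq1$, and $\epsilon$ denotes an arbitrarily small positive number. Unless a field or a torsor is explicitly fixed, implied constants depend only on $F$, $G$, $V$, $\epsilon$ and the degrees and dimensions involved.

\section{Lattices and heights}\label{seclattices}

\subsection{Preliminary results}
We collect the results from the literature that will be used, and a summation lemma.

\subsubsection{}
Let $\Lambda$ be a lattice in a real normed space of dimension $N$, and let $\lambda_1\leq\dots\leq\lambda_N$ be its successive minima. By Minkowski's second theorem, the product $\lambda_1\cdots\lambda_N$ is comparable to the covolume of $\Lambda$, when the unit ball is given volume~$1$. By Mahler's transference theorem, the first minimum of the dual lattice, for the dual norm, is comparable to $\lambda_N^{-1}$. For both, see \cite[Chapter VIII]{Cassels}. By \cite{BHW}, one has for $R>0$ that
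\begin{equation}\label{count}
\#\{x\in\Lambda\mid\|x\|\leq R\}\ll\prod_{i=1}^N\max\Big(1,\frac R{\lambda_i}\Big)=\max_{0\leq j\leq N}\frac{R^j}{\lambda_1\cdots\lambda_j}.
\end{equation}
All these constants depend only on $N$.

We also use the Schwartz--Zippel bound: a fixed closed subvariety of dimension $D$ of an affine space has $O((\#S)^D)$ points with all coordinates in a finite set $S$.

\subsubsection{}
We need the following bounds for numbers of fields.

\begin{thm}\label{known}
\begin{enumerate}
\item {\normalfont(\cite{DH}, \cite{Bh4}, \cite{Bh5}, \cite{BSW})} If $n\leq 5$, there are $O(X^{1+\epsilon})$ extensions $K/F$ of degree $n$ with $\Delta_K\leq X$.
\item {\normalfont(\cite{Wright}, \cite[Proposition 1.3]{EV})} The number of Galois extensions $L/F$ of degree $n$ with $\Delta_L\leq X$ is $O(X^{\alpha(n)+\epsilon})$, where $\alpha(2)=1$, $\alpha(3)=\alpha(4)=1/2$, and $\alpha(n)=3/8$ for $n>4$.
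\end{enumerate}
\end{thm}

\begin{lem}\label{dominated}
Let $a>0$ and let $(\mathcal N_i)_i$ be a countable family of non-negative functions such that $\mathcal N_i(B)/B^a\to c_i$ when $B\to\infty$. Suppose that
$$\mathcal N_i(B)\leq u_iB^a+E_i(B),$$
where $u_i\geq0$, $E_i\geq 0$, $\sum_iu_i<\infty$ and $\sum_iE_i(B)=o(B^a)$. Then $\sum_ic_i$ converges and is the limit of $\sum_i\mathcal N_i(B)/B^a$.
\end{lem}
\begin{proof}
As $E_i(B)=o(B^a)$, one has $c_i\leq u_i$. For a finite set of indices $I$, the lower limit of $\sum_i\mathcal N_i(B)/B^a$ is at least $\sum_{i\in I}c_i$, and the upper limit is at most $\sum_{i\in I}c_i+\sum_{i\notin I}u_i$. It remains to let $I$ grow.
\end{proof}

\subsection{Ideal lattices}
Let $K$ be a number field of degree $N$ over $\QQ$ and set $\Delta=\Delta_K$. The letter $\sigma$ runs over the $N$ embeddings $K\to\CC$.

\begin{mydef}
An ideal lattice of $K$ is a pair $(\fa,t)$, where $\fa$ is a fractional ideal and $t=(t_\sigma)_\sigma$ is a family of positive numbers with $t_{\overline\sigma}=t_\sigma$ and $\prod_\sigma t_\sigma=\Nm\fa$. We regard it as the lattice $\fa\subset K\otimes\RR$ with the norm $\|x\|=\max_\sigma|\sigma x|/t_\sigma$.

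Two ideal lattices $(\fa,t)$ and $(\fa',t')$ are said to be close if there exists $\beta\in K^\times$ with $\fa'=\beta\fa$ and $1/2\leq t'_\sigma/(|\sigma\beta|t_\sigma)\leq2$ for every $\sigma$.
\end{mydef}
For close lattices, multiplication by $\beta$ is an isomorphism which changes norms, and hence minima, by a factor of at most $2$.

\begin{lem}\label{minima}
Let $(\fa,t)$ be an ideal lattice of $K$.
\begin{enumerate}
\item One has $\lambda_1\geq 1$ and $\lambda_1\cdots\lambda_N\asymp\Delta^{1/2}$.
\item There exists a non-zero $\omega\in\fa^{-1}\fd_K^{-1}$ with $|\sigma\omega|t_\sigma\ll\lambda_N^{-1}\leq 1$ for every $\sigma$.
\item One has $\lambda_N\ll\Delta^{1/N}$.
\item The number of $x\in\fa$ with $\|x\|\leq 2B^{1/N}$ is $O(B\Delta^{-1/2}+B^{1/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
\begin{enumerate}
\item A non-zero $x\in\fa$ satisfies $\prod_\sigma|\sigma x|\geq\Nm\fa$, so $\|x\|\geq1$. For the usual measure, the covolume of $\fa$ is comparable to $\Delta^{1/2}\Nm\fa$ and the volume of the unit ball to $\Nm\fa$.
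\item The dual of $\fa$ for the trace form is $\fa^{-1}\fd_K^{-1}$, and the dual norm is comparable to $\max_\sigma|\sigma\omega|t_\sigma$. We apply the transference theorem.
\item For $\omega$ as in (2), one has $\Delta^{-1}\leq\prod_\sigma|\sigma\omega|t_\sigma\ll\lambda_N^{-N}$.
\item We use (\ref{count}) and write $\theta=j/N$. If $\theta\leq1/2$, the $j$-th term is $O(B^{1/2})$. If $\theta\geq1/2$, Parts (1) and (3) give $\lambda_1\cdots\lambda_j\gg\Delta^{\theta-1/2}$, so the term is $O(B^\theta\Delta^{1/2-\theta})$. This expression is monotone in $\theta$, and its values at $1/2$ and at $1$ are $B^{1/2}$ and $B\Delta^{-1/2}$.\qedhere
\end{enumerate}
\end{proof}

The first part of the next lemma is a standard estimate for the size of the Arakelov class group. The second part says that few ideal lattices have a large last minimum.

\begin{lem}\label{classes}
\begin{enumerate}
\item There is a set of $O(\Delta^{1/2+\epsilon})$ ideal lattices such that every ideal lattice of $K$ is close to one of them.
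\item For $A\geq1$, there is a set of $O(\Delta^{1+\epsilon}/A)$ ideal lattices such that every ideal lattice of $K$ with $\lambda_N^N\geq A$ is close to one of them.
\end{enumerate}
\end{lem}
\begin{proof}
The field $K$ has $O(X^{1+\epsilon})$ integral ideals of norm at most $X$, uniformly in~$K$, since the coefficients of $\zeta_K$ are bounded by those of $\zeta^N$. Moreover, the families $t$ with $|\log t_\sigma|\ll\log(2\Delta)$ can be divided into $O(\Delta^\epsilon)$ classes, within each of which every $t_\sigma$ varies by a factor of at most $2$. In both parts, we will rescale $(\fa,t)$ to $(\fa',t')=(\beta\fa,(|\sigma\beta|t_\sigma)_\sigma)$, with $t'$ in this range. It then suffices to count the ideals $\fa'$ and to pick one lattice for each ideal and each class that occurs.
\begin{enumerate}
\item Lemma \ref{minima}(1), applied to $(\fa^{-1},t^{-1})$, provides a non-zero $\beta\in\fa^{-1}$ with $t'_\sigma\ll\Delta^{1/(2N)}$. The ideal $\fa'$ is integral and $1\leq\Nm\fa'=\prod_\sigma t'_\sigma\ll\Delta^{1/2}$. In particular, $t'_\sigma\gg\Delta^{-1/2}$.
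\item Take $\beta=\omega$ as in Lemma \ref{minima}(2). Then $t'_\sigma\ll A^{-1/N}$, and the ideal $\fa'\fd_K$ is integral of norm $\Delta\prod_\sigma t'_\sigma\ll\Delta/A$. As this norm is at least $1$, one has $t'_\sigma\gg\Delta^{-1}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Points of the projective space}
Let $P=(x_0:\dots:x_m)\in\PP^m(K)$ and let $\fa$ be the fractional ideal generated by the $x_i$. The height of $P$ relative to $K$ is
$$H_K(P)=(\Nm\fa)^{-1}\prod_\sigma\max_i|\sigma x_i|.$$
Set $t_\sigma=H_K(P)^{-1/N}\max_i|\sigma x_i|$. Then $(\fa,t)$ is an ideal lattice, which we call the \emph{lattice of $P$}. It is well defined up to rescaling by $K^\times$, and
\begin{equation}\label{coordinates}
x_i\in\fa,\qquad\|x_i\|\leq H_K(P)^{1/N}\qquad(0\leq i\leq m).
\end{equation}

\begin{prop}\label{uniform}
\begin{enumerate}
\item The number of $P\in\PP^m(K)$ with $H_K(P)\leq B$ is
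$$O\big(B^{m+1}\Delta^{-m/2+\epsilon}+B^{(m+1)/2}\Delta^{1/2+\epsilon}\big).$$
\item The number of those whose lattice satisfies $\lambda_N\ll B^{1/N}$ is $O(B^{m+1}\Delta^{-m/2+\epsilon})$.
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{coordinates}), such a point has coordinates of norm at most $2B^{1/N}$ in one of the $O(\Delta^{1/2+\epsilon})$ lattices of Lemma \ref{classes}(1). Part (1) follows from Lemma \ref{minima}(4). In the situation of Part (2), the bound (\ref{count}) leaves $O(B\Delta^{-1/2})$ choices for each coordinate.
\end{proof}

\section{Proof for symmetric powers}\label{secsym}
In this section, $K$ runs over the isomorphism classes of extensions of $F$ of degree~$n$, and $N=nd$. We write $\tau_1,\dots,\tau_n$ for the $F$-embeddings $K\to\oF$.

\subsection{Contribution of one field}
Let $U\subset\Sym^n\PP^m$ be a dense open contained in the locus of sums of distinct points. For $P\in\PP^m(K)$, we write $y_P=\sum_j\tau_j(P)$, so that $H(y_P)=H_K(P)$. We set
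$$\mathcal N_K(B):=\#\{P\in\PP^m(K)\mid y_P\in U(F),\ H_K(P)\leq B\}.$$
An irreducible point of $U(F)$ is of the form $y_P$ for a unique $K$ and for exactly $\#\Aut(K/F)$ points $P$. Conversely, every $y_P\in U(F)$ is irreducible. The number to be estimated in Theorem \ref{thmsym} is therefore
\begin{equation}\label{sumfields}
\sum_K\frac{\mathcal N_K(B)}{\#\Aut(K/F)}.
\end{equation}

\begin{lem}\label{onefield}
For fixed $K$, one has $\mathcal N_K(B)\sim_{B\to\infty}c_m(K)B^{m+1}$.
\end{lem}
\begin{proof}
Without the condition $y_P\in U(F)$, this is Schanuel's theorem \cite{Schanuel}. The points with $H_K(P)\leq B$ have coordinates of norm at most $2B^{1/N}$ in one of finitely many lattices. If $y_P\notin U(F)$, these coordinates are a zero of a fixed non-zero polynomial on $(K\otimes_\QQ\CC)^{m+1}$. By the Schwartz--Zippel bound, there are $O(B^{m+1-1/N})$ such points.
\end{proof}

\subsection{Fields generated by points in general position}
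Let $r,s\geq1$ be integers with $\binom{r+s}{r}\geq n$. We set
$$\kappa:=(r+1)(2s+1).$$

\subsubsection{}
We begin with the geometric input.

\begin{mydef}
Vectors $z_1,\dots,z_n\in\oF^{r+1}$ are said to be $s$-independent if the map $f\mapsto(f(z_j))_j$, from the forms of degree $s$ to $\oF^n$, is surjective. A point $P\in\PP^r(K)$ is said to be $s$-general if the $n$ conjugates of a coordinate vector of $P$ are $s$-independent.
\end{mydef}
This is an open condition, invariant under rescaling each vector. It is non-empty, because the evaluations at vectors span the dual of the space of forms, whose dimension is at least $n$. Vectors which are $s$-independent define distinct points of~$\PP^r$. In particular, an $s$-general point generates $K$ over $F$.

\begin{lem}\label{catalecticant}
Let $z_1,\dots,z_n$ be $s$-independent and let $\omega_1,\dots,\omega_n\in\oF^\times$. The linear form
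$$\ell:f\mapsto\sum_j\omega_jf(z_j)$$
on the forms of degree $2s+1$ determines the subset $\{[z_1],\dots,[z_n]\}$ of $\PP^r(\oF)$.
\end{lem}
\begin{proof}
Let $J$ be the space of forms $f$ of degree $s+1$ such that $\ell(fq)=0$ for every form $q$ of degree $s$. It depends only on $\ell$. Choose forms $q_j$ of degree $s$ with $q_j(z_j)=1$ and $q_j(z_i)=0$ for $i\neq j$. Since $\ell(fq_j)=\omega_jf(z_j)$, the space $J$ consists exactly of the forms vanishing at all $z_j$.

We show that $J$ has no other common zero. Let $[z]$ be different from all $[z_j]$. The $q_j$, together with the forms vanishing at all $z_j$, span the forms of degree $s$. Hence there are an index $j$ and a form $q$ of degree $s$ with $q(z)\neq0$ and $q(z_i)=0$ for $i\neq j$. Multiply $q$ by a linear form vanishing at $z_j$ but not at $z$. The product lies in $J$ and does not vanish at $z$.
\end{proof}

\subsubsection{}
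The following proposition is the main step of the proof.

\begin{prop}\label{fewfields}
Let $\mathcal K(B)$ be the set of $K$ for which $\PP^r(K)$ contains an $s$-general point $P$ with $H_K(P)\leq B$.
\begin{enumerate}
\item Every $K\in\mathcal K(B)$ satisfies $\Delta_K\ll B^{2s}$.
\item One has $\#\mathcal K(B)\ll B^\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $x=(x_0,\dots,x_r)$ be coordinates of such a point and let $(\fa,t)$ be its lattice. By (\ref{coordinates}), a monomial $x^I$ of degree $k$ lies in the ideal lattice $(\fa^k,t^k)$, where it has norm at most $B^{k/N}$.
\begin{enumerate}
\item The matrix $(\tau_j(x^I))_{j,\,|I|=s}$ has rank $n$, so the monomials of degree $s$ span $K$ over $F$. Multiplying them by a fixed $\ZZ$-basis of $\OO_F$, we find $N$ independent vectors of norm $O(B^{s/N})$ in $(\fa^s,t^s)$. Lemma \ref{minima}(1) gives $\Delta_K^{1/2}\ll B^s$.
\item Set $k=2s+1$. By Lemma \ref{minima}(2), there is a non-zero $\omega\in\fa^{-k}\fd_K^{-1}$ with $|\sigma\omega|t_\sigma^k\ll1$ for every $\sigma$. For $|I|=k$, we define
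$$a_I:=\Tr_{K/F}(\omega x^I)=\sum_{j=1}^n\tau_j(\omega)\tau_j(x)^I.$$
By Lemma \ref{catalecticant}, the vector $(a_I)_I$ determines the set of conjugates of $P$, and hence $K$. It suffices to count these vectors.

As $\omega x^I\in\fd_K^{-1}$, one has $a_I\in\fd_F^{-1}$. All archimedean absolute values of $a_I$ are $O(B^{k/N})$. Thus $a_I$ belongs to a set $S\subset F$, independent of $K$ and $P$, with
$$\#S\ll B^{kd/N}=B^{k/n}.$$
On the other hand, let $\Sigma$ be the Zariski closure of the image of the map
$$(z_1,\dots,z_n)\mapsto\Big(\sum_jz_j^I\Big)_{|I|=k},\qquad z_j\in\oF^{r+1}.$$
Its dimension is at most $n(r+1)$. Taking $z_j=\tau_j(\omega)^{1/k}\tau_j(x)$ shows that $(a_I)_I\in\Sigma$. By the Schwartz--Zippel bound, the number of vectors $(a_I)_I$ is $O((\#S)^{n(r+1)})=O(B^\kappa)$.\qedhere
\end{enumerate}
\end{proof}

We deduce a bound of the type proven in \cite{LOT}, in the form in which we need it.

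\begin{cor}\label{fieldcount}
The number of $K$ with $\Delta_K\leq X$ is $O(X^\kappa)$.
\end{cor}
\begin{proof}
By Lemma \ref{minima}(3), there is a $\QQ$-basis $b_1,\dots,b_N$ of $K$ consisting of integers whose conjugates are $O(\Delta_K^{1/N})$. Write $x_i=\sum_lu_{il}b_l$. Some $n\times n$ minor of the matrix $(\tau_j(x)^I)_{j,\,|I|=s}$ is a non-zero polynomial of degree $ns$ in the variables $u_{il}$. It is therefore non-zero for some integers $0\leq u_{il}\leq ns$. The resulting point is $s$-general and has height $H_K\ll\Delta_K$. We conclude by Proposition \ref{fewfields}(2).
\end{proof}

\subsection{Asymptotic formula}
\subsubsection{}
We first treat arbitrary $n$.

\begin{thm}\label{general}
Let $r,s\geq1$ be such that $\binom{r+s}r\geq n$ and $m\geq2\kappa+2s$. Let $U$ be the set of sums of $n$ points whose vectors of first $r+1$ coordinates are $s$-independent. Then the conclusion of Theorem \ref{thmsym} holds for $U$.
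\end{thm}
\begin{proof}
If $P$ is counted by $\mathcal N_K(B)$, its projection to $\PP^r(K)$ is $s$-general and has height at most $B$. Hence $\mathcal N_K(B)=0$ unless $K\in\mathcal K(B)$. By Proposition \ref{uniform}(1), one has $\mathcal N_K(B)\ll u_KB^{m+1}+E_K(B)$, where
$$u_K=\Delta_K^{-m/2+\epsilon},\qquad E_K(B)=B^{(m+1)/2}\Delta_K^{1/2+\epsilon}\,\mathbf 1_{\mathcal K(B)}(K).$$
As $m/2>\kappa$, Corollary \ref{fieldcount} gives $\sum_Ku_K<\infty$. Proposition \ref{fewfields} gives
$$\sum_KE_K(B)\ll B^{(m+1)/2+\kappa+s+2s\epsilon},$$
which is $o(B^{m+1})$ because $\kappa+s\leq m/2$. We apply Lemmas \ref{onefield} and \ref{dominated} to the sum (\ref{sumfields}).
\end{proof}

For $r=s=\lceil\log_2n\rceil$, one has $\binom{2s}s\geq2^s\geq n$ and
$$2\kappa+2s=4s^2+8s+2\leq4(s+1)^2.$$
This proves Theorem \ref{thmsym} under Condition (1).

\begin{rem}
\normalfont
Taking the least $r=s$ with $\binom{2s}s\geq n$, one sees that $m\geq(1+o(1))(\log_2n)^2$ suffices when $n\to\infty$.
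\end{rem}

\subsubsection{}
We now prove Theorem \ref{thmsym} under Condition (2). Let $n\leq5$ and $m\geq3$. By Theorem \ref{known}(1), the series $\sum_K\Delta_K^{-m/2+\epsilon}$ converges.

Suppose that $m\geq n-1$, and let $U$ be the set of sums of linearly independent points. If $P$ is counted by $\mathcal N_K(B)$, its coordinates span $K$ over $F$. Multiplying them by a basis of $\OO_F$, we see that the lattice of $P$ satisfies $\lambda_N\ll B^{1/N}$. Proposition \ref{uniform}(2) gives $\mathcal N_K(B)\ll B^{m+1}\Delta_K^{-m/2+\epsilon}$, and Lemma \ref{dominated} applies.

The only remaining case is $n=5$ and $m=3$. Let $U$ be the set of sums of five points which span $\PP^3$ and whose coordinate vectors are $2$-independent.

\begin{lem}\label{quintic}
One has $\mathcal N_K(B)\ll B^4\Delta_K^{-3/2+\epsilon}+B^3\Delta_K^{-1+\epsilon}$.
\end{lem}
\begin{proof}
Set $R=B^{1/N}$. By Proposition \ref{uniform}(2), the points whose lattice satisfies $\lambda_N\leq R$ are accounted for by the first term. Let $Q\geq1$ be a power of $2$, and consider the points whose lattice satisfies $BQ\leq\lambda_N^N<2BQ$. The four coordinates of such a point are independent over $F$, so $\lambda_{4d}\ll R$. As $N=5d$, the number of vectors of norm at most $2R$ in a lattice close to it is
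$$\ll\frac{R^N}{\lambda_1\cdots\lambda_N}\prod_i\max\Big(1,\frac{\lambda_i}R\Big)\ll\frac B{\Delta_K^{1/2}}\Big(\frac{\lambda_N}R\Big)^d\ll\frac{BQ^{1/5}}{\Delta_K^{1/2}}.$$
By Lemma \ref{classes}(2), the number of points under consideration is
$$\ll\frac{\Delta_K^{1+\epsilon}}{BQ}\cdot\frac{B^4Q^{4/5}}{\Delta_K^2}=B^3\Delta_K^{-1+\epsilon}Q^{-1/5}.$$
The sum over $Q$ converges.
\end{proof}

By Proposition \ref{fewfields}(1) with $r=3$ and $s=2$, only fields with $\Delta_K\ll B^4$ contribute. By Theorem \ref{known}(1), the sum of $B^3\Delta_K^{-1+\epsilon}$ over these fields is $o(B^4)$. Lemma \ref{dominated} applies once more, and the proof of Theorem \ref{thmsym} is complete.

\subsubsection{}
We record the converse which was mentioned in the introduction.

\begin{prop}\label{converse}
Let $n\geq2$ and $m\geq3$. Suppose that some dense open of $\Sym^n\PP^m_F$ has $O(B^{m+1})$ irreducible points with $H\leq B$. Then the number of $K$ with $\Delta_K\leq X$ is $O(X^{m/2+\epsilon})$.
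\end{prop}
\begin{proof}
We may shrink the open so that it consists of sums of distinct points. Applying Lemma \ref{onefield} to finitely many terms of (\ref{sumfields}), we see that the partial sums of $\sum_Kc_m(K)$ are bounded. By the Brauer--Siegel theorem, $c_m(K)\gg\Delta_K^{-m/2-\epsilon}$.
\end{proof}

\section{Proof for linear quotients}\label{seclin}
We keep the notation of Paragraph \ref{parlin} and write $g=\#G$. Let $\widetilde U\subset\PP(V)$ be a dense $G$-stable open on which $G$ acts freely, and let $U=\widetilde U/G$.

\subsection{Twists}
\subsubsection{}
For a continuous homomorphism $\varphi:\Gamma_F\to G$, we denote by $L=L_\varphi$ the fixed field of its kernel, by $G_\varphi$ its image, and by $Z_\varphi$ the centralizer of $G_\varphi$. We set
$$V_\varphi:=\{x\in V\otimes_FL\mid\gamma(x)=\varphi(\gamma)^{-1}x\text{ for every }\gamma\in\Gamma_F\}.$$
By Galois descent, this is an $F$-vector space with $V_\varphi\otimes_FL=V\otimes_FL$. Let $\mathcal N_\varphi(B)$ be the number of points of $\PP(V_\varphi)(F)$ which lie in $\widetilde U(\oF)$ and satisfy $H\leq B$.

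Let $y\in U(F)$ and let $x\in\widetilde U(\oF)$ lie over $y$. There is a unique homomorphism $\varphi$ with $\gamma(x)=\varphi(\gamma)^{-1}x$ for every $\gamma$. By Hilbert's Theorem 90, the point $x$ belongs to $\PP(V_\varphi)(F)$. Replacing $x$ by $hx$ conjugates $\varphi$ by $h$. It follows that
\begin{equation}\label{sumtorsors}
\#\{y\in U(F)\mid H(y)\leq B\}=\sum_{[\varphi]}\frac{\mathcal N_\varphi(B)}{\#Z_\varphi},
\end{equation}
where $[\varphi]$ runs over the conjugacy classes of homomorphisms, that is, over the isomorphism classes of $G$-torsors.

The restriction of $H$ to $\PP(V_\varphi)(F)$ is the height defined by an adelic metric on~$\OO(1)$. Schanuel's theorem holds for all such heights \cite{Peyre}: the number of points with $H\leq B$ is asymptotic to $c_\varphi B^\nu$, where $c_\varphi>0$ is Peyre's constant. Proper closed subsets are negligible as in Lemma \ref{onefield}. Thus $\mathcal N_\varphi(B)\sim c_\varphi B^\nu$ for fixed $\varphi$. We will verify the hypotheses of Lemma \ref{dominated}, which then gives Theorem \ref{thmlin} with
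\begin{equation}\label{constant}
C=\sum_{[\varphi]}\frac{c_\varphi}{\#Z_\varphi}.
\end{equation}
The trivial torsor shows that $C>0$.

\subsubsection{}
For $x\in V_\varphi$, the set of the coordinates $(hx)_i$, where $h\in G$ and $1\leq i\leq\nu$, is stable under $\Gal(L/F)$. Let $\fc(x)$ be the $\OO_L$-module that they generate. For a Galois invariant fractional ideal $\fa$ of $L$, we define
$$\Lambda(\fa):=\{x\in V_\varphi\mid\fc(x)\subset\fa\},\qquad\|x\|:=\frac{\max_{\sigma,h,i}|\sigma((hx)_i)|}{(\Nm\fa)^{1/[L:\QQ]}},$$
where $\sigma$ runs over the embeddings $L\to\CC$. This is a normed lattice of rank $\nu d$. The argument of Lemma \ref{minima}(1) shows that $\lambda_1\geq1$.

\begin{lem}\label{representatives}
There is a set of $O(\Delta_L^\epsilon)$ invariant ideals $\fa$ such that every point of $\PP(V_\varphi)(F)$ with $H\leq B$ has a representative $x$ in one of the $\Lambda(\fa)$ with $\|x\|\ll B^{1/d}$.
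\end{lem}
\begin{proof}
The invariant ideals form at most $h_F\prod_ve_v\ll\Delta_L^\epsilon$ classes modulo $F^\times$, where $e_v$ is the ramification index in $L$ of the finite place $v$ of $F$. Fix one ideal in each class. After scaling $x$ by $F^\times$, we may assume that $\fc(x)$ is one of these ideals~$\fa$. The number $m_\sigma=\max_{h,i}|\sigma((hx)_i)|$ depends only on $\sigma|_F$. By Dirichlet's unit theorem, after scaling by $\OO_F^\times$, we may assume that all $m_\sigma$ are comparable. Then
$$H(x)=\Big((\Nm\fa)^{-1}\prod_\sigma m_\sigma\Big)^{1/[L:F]}\asymp\|x\|^d.\qedhere$$
\end{proof}

\subsection{Representations containing the regular one}
Suppose that $g>4$ and $V=F[G]\oplus W$. Let $\widetilde U$ be the set of points $(a:w)$ for which $a$ is invertible in the group algebra. It is $G$-stable. The action on it is free, since $ha$ is proportional to an invertible $a$ only for $h=1$.

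\begin{prop}\label{regular}
One has $\mathcal N_\varphi(B)\ll B^\nu\Delta_L^{-[G:G_\varphi]/2+\epsilon}$.
\end{prop}
\begin{proof}
A change of basis of $V$ changes $H$ by a bounded factor. We may therefore use a basis formed by the elements of $G$ and a basis of $W$. Then $\Lambda(\fa)=\Lambda'\oplus\Lambda''$, with the maximum norm, where the summands correspond to $F[G]$ and to $W$. The lattice $\Lambda'$ consists of the sums $\sum_ha_hh$ with $a_h\in\fa$ and $\gamma(a_h)=a_{\varphi(\gamma)h}$. It is thus the sum of $[G:G_\varphi]$ copies of the ideal lattice $(\fa,t)$ of $L$ with all $t_\sigma$ equal. The minima of $\Lambda''$ are at least $1$. By Lemma \ref{minima}(1), the minima of $\Lambda(\fa)$ satisfy
$$\lambda_1\cdots\lambda_{\nu d}\gg\Delta_L^{[G:G_\varphi]/2}.$$

For $z\in V$, the map $u_z:(a,w)\mapsto az$ is a $G$-equivariant endomorphism of $V$. Fix a $\QQ$-basis of $V$ consisting of vectors $z$ for which $u_z$ has entries in $\OO_F$. These $u_z$ preserve $\Lambda(\fa)$, and $\|u_zx\|\ll\|x\|$. If $x\in\Lambda(\fa)$ represents a point of $\widetilde U$, the map $z\mapsto u_zx$ is injective. Hence $\lambda_{\nu d}\ll\|x\|$.

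Consequently, a lattice of Lemma \ref{representatives} which contributes to $\mathcal N_\varphi(B)$ has all its minima $O(B^{1/d})$. By (\ref{count}), it contains $O(B^\nu\Delta_L^{-[G:G_\varphi]/2})$ vectors of norm $O(B^{1/d})$.
\end{proof}

Each field $L$ arises from a bounded number of homomorphisms $\varphi$. Since $g>4$, the index $[G:G_\varphi]$ is at least $3$ if $\#G_\varphi=2$, and at least $2$ if $\#G_\varphi\in\{3,4\}$. Thus
$$[G:G_\varphi]/2>\alpha(\#G_\varphi)$$
for every non-trivial $\varphi$. By Theorem \ref{known}(2), the sum of $\Delta_L^{-[G:G_\varphi]/2+\epsilon}$ over all $\varphi$ converges. Lemma \ref{dominated} gives Theorem \ref{thmlin} under Condition (1).

\subsection{Representations with eigenspaces of large codimension}
Suppose that all eigenspaces of non-trivial elements have codimension at least $c:=4g^4$. Let $\widetilde U$ be the whole locus where $G$ acts freely.

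\subsubsection{}
Let $f=f(\varphi)$ be the product of the norms of the primes of $F$ which ramify in $L$ and do not divide $g$. Let $\mathfrak R$ be the product of the primes of $L$ above them. The primes dividing $g$ contribute a bounded factor to $\Delta_L$, and the others are tamely ramified. Hence
\begin{equation}\label{conductor}
\Delta_L\ll f^{[L:F]-1},\qquad\Nm\mathfrak R\geq f^{[L:F]/g}.
\end{equation}
In particular, by Theorem \ref{known}(2),
\begin{equation}\label{torsorcount}
\#\{\varphi\mid f(\varphi)\leq X\}\ll X^g.
\end{equation}

\begin{lem}\label{twistedminima}
Let $\fa$ be an invariant ideal of $L$. For the lattice $\Lambda(\fa)$, one has:
\begin{enumerate}
\item $\lambda_{\nu d}\ll f^{1/d}$;
\item $\lambda_1\cdots\lambda_{\nu d}\gg f^{c/g}$;
\item $f\ll\|x\|^{2g^2d}$ for every $x\in\Lambda(\fa)$ which represents a point of $\widetilde U$.
\end{enumerate}
\end{lem}
\begin{proof}
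Let $M=\bigcap_{h\in G}h\OO_F^\nu$. It is a $G$-stable lattice of $V$, and by flatness one has $\Lambda(\fa)=V_\varphi\cap(M\otimes_{\OO_F}\fa)$.

We start with a local observation. Let $\fP$ divide $\mathfrak R$, let $\gamma$ generate its inertia group and set $h_\fP=\varphi(\gamma)\neq1$. Let $\pi\in L$ be a uniformizer at $\fP$ and let $j$ be the valuation of $\fa$ at $\fP$. For $x\in\Lambda(\fa)$, the vector $y=\pi^{-j}x$ lies in $M_\fP=M\otimes\OO_{L,\fP}$. It satisfies $\gamma(y)=(\pi/\gamma\pi)^jh_\fP^{-1}y$ and $\gamma(y)\equiv y$ modulo $\fP M_\fP$. Therefore
\begin{equation}\label{eigen}
h_\fP y\equiv(\pi/\gamma\pi)^jy\pmod{\fP M_\fP}.
\end{equation}
The eigenvalue does not depend on $x$. As $\fP\nmid g$, the multiplicities of the eigenvalues of $h_\fP$ are preserved by reduction. So the reductions of all the vectors $y$ lie in one subspace of $M_\fP/\fP M_\fP$ of codimension at least $c$.
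\begin{enumerate}
\item By Lemma \ref{minima}(3) and (\ref{conductor}), there is a $\QQ$-basis of $L$ consisting of elements $a\in\fa$ whose conjugates are $O(f^{1/d}(\Nm\fa)^{1/[L:\QQ]})$. For such $a$, and for $z$ in a fixed $\ZZ$-basis of $M$, the vector
$$\sum_{\gamma\in\Gal(L/F)}\gamma(a)\varphi(\gamma)z$$
lies in $\Lambda(\fa)$ and has norm $O(f^{1/d})$. These vectors span $V_\varphi$ over $\QQ$, because the map $\sum_\gamma\varphi(\gamma)\gamma:V\otimes L\to V_\varphi$ is multiplication by $[L:F]$ on $V_\varphi$.
\item We can choose $F$-independent $x_1,\dots,x_\nu\in\Lambda(\fa)$ with $\|x_i\|\leq\lambda_{d(i-1)+1}$. Their determinant is non-zero, and by the observation it lies in $\fa^\nu\mathfrak R^c$. Taking its norm to $\QQ$ gives $\prod_i\|x_i\|^{[L:\QQ]}\gg(\Nm\mathfrak R)^c$. By (\ref{conductor}),
$$\lambda_1\cdots\lambda_{\nu d}\geq\prod_i\|x_i\|^d\gg f^{c/g}.$$
\item For $h\neq1$, the vectors $x$ and $hx$ are not proportional. Choose a non-zero $2\times2$ minor $\mu_h$ of the matrix that they form. It lies in $\fa^2$. By (\ref{eigen}), it lies in $\fa^2\fP$ whenever $h_\fP=h$. Hence $\prod_{h\neq1}\mu_h$ is a non-zero element of $\fa^{2(g-1)}\mathfrak R$. Taking norms, we obtain $\Nm\mathfrak R\ll\|x\|^{2(g-1)[L:\QQ]}$. We conclude by (\ref{conductor}).\qedhere
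\end{enumerate}
\end{proof}

\subsubsection{}
We can now finish the proof. Set $t_0=2g^3+1$. We apply (\ref{count}) to $\Lambda(\fa)$ with $R\asymp B^{1/d}$, and write $t=\nu-j/d$. If $t\geq t_0$, the $j$-th term is $O(B^{\nu-t_0})$, because $\lambda_1\geq1$. If $t\leq t_0$, Parts (1) and (2) of Lemma \ref{twistedminima} give $\lambda_1\cdots\lambda_j\gg f^{c/g-t}$, so the term is $O(B^\nu f^{t_0-c/g})$. By Part (3), one has $\mathcal N_\varphi(B)=0$ unless $f\leq C_0B^{2g^2}$, for a constant $C_0$. Together with Lemma \ref{representatives}, this yields $\mathcal N_\varphi(B)\ll u_\varphi B^\nu+E_\varphi(B)$, where
$$u_\varphi=f^{1-2g^3+\epsilon},\qquad E_\varphi(B)=B^{\nu-t_0}f^\epsilon\,\mathbf 1_{\{f\leq C_0B^{2g^2}\}}.$$
Since $2g^3-1>g$, the bound (\ref{torsorcount}) gives $\sum_\varphi u_\varphi<\infty$. It also gives
$$\sum_\varphi E_\varphi(B)\ll B^{\nu-t_0+2g^3+2g^2\epsilon}=B^{\nu-1+2g^2\epsilon}=o(B^\nu).$$
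Applying Lemma \ref{dominated} to (\ref{sumtorsors}) proves Theorem \ref{thmlin} under Condition (2).

\end{document}
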